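\documentclass[a4paper,10pt,DIV=13]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,lmodern,enumitem,hyperref}
\setlist{nosep,leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Fb}{\mathcal F_\beta}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Ent}{\mathsf{Ent}}
\newcommand{\Poi}{\mathsf{Poi}}
\newcommand{\Bin}{\mathsf{Bin}}
\newcommand{\Leb}{\mathsf{Leb}}
\newcommand{\Pst}{\mathcal P_{\mathrm{stat}}}
\newcommand{\La}{\Lambda}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\mathsf e}
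\newcommand{\bb}{\mathsf b}
\newcommand{\uu}{\mathsf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\hal}{\tfrac12}

\title{\LARGE DLR variational principle for Coulomb and Riesz gases and absence of first-order melting in the two-dimensional electron gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the logarithmic, Coulomb and Riesz gases with exponent $\max(d-2,0)\le s<d$, in any dimension $d$ and at any temperature. We prove that a stationary point process of finite energy solves the Dobrushin--Lanford--Ruelle (DLR) equations if and only if it minimizes the free energy.

We then prove that, for $d\ge2$ and $d-1\le s<d$, all these equilibrium states have the same energy and entropy, and that the free energy is continuously differentiable in the temperature. The borderline case $d=2$, $s=1$ is the two-dimensional electron gas. For this system we also show that the quantum ground state energy is continuously differentiable in the density. Thus neither the thermal nor the quantum melting of the planar Wigner crystal can be of first order, as predicted by Jamei, Kivelson and Spivak.
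\end{abstract}

\section{Introduction}
\subsection{Coulomb and Riesz gases}
Fix $d\ge1$ and $\max(d-2,0)\le s<d$, and let
\[
g(x):=|x|^{-s}\ \text{ if }s>0,\qquad g(x):=-\log|x|\ \text{ if }s=0,\qquad \alpha:=d-s\in(0,2].
\]
A configuration $X$ of unit charges in a bounded set $\La\subset\R^d$, immersed in a uniform background of opposite sign, has energy
\begin{equation}\label{F}
F_\La(X):=\hal\iint_{\La^2,\ x\ne y}g(x-y)\,d(X-\Leb)(x)\,d(X-\Leb)(y).
\end{equation}
At inverse temperature $\beta>0$ it receives the weight $e^{-\beta F_\La(X)}$. The case $d=1$, $s=0$ is the log-gas of random matrix theory, and $s=d-2$ is the Coulomb gas. The case $d=2$, $s=1$ describes electrons confined to a plane and interacting through the usual three-dimensional Coulomb potential. We call it the \emph{two-dimensional electron gas}.

In infinite volume, equilibrium can be defined locally, by the DLR equations, or globally, by minimizing a free energy. Chabredier and Lebl\'e~\cite{CL} recently connected the two notions for the one-dimensional log-gas, whose equilibrium state is unique. For $d\ge2$, one expects instead that the gas freezes at low temperature. This leads to the two questions studied here.
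\begin{center}
\emph{Do the two notions of equilibrium agree in every dimension?\\ Can two equilibrium states with different energies coexist?}
\end{center}

\subsection{DLR equations}
Let $\Pst$ be the set of stationary point processes of intensity one on $\R^d$, and let $\La$ be a bounded Borel set of positive measure. We write $X_\La$ for the restriction of $X$ to $\La$, and $\Bin_{\La,n}$ for the law of $n$ independent uniform points in $\La$. If $Y$ is a configuration in $\La$ with $n=X(\La)$ points, the \emph{move function} is
\begin{equation}\label{move}
\mathsf M_\La(Y,X):=\lim_{R\to\infty}\iint_{\La\times\La^c}g(x-y)\,\chi(y/R)\,d(Y-X_\La)(x)\,d(X-\Leb)(y),
\end{equation}
where $\chi\in C_c^\infty(\R^d,[0,1])$ equals $1$ near the origin. We show in Section~\ref{sec:move} that, under any $P\in\Pst$ of finite energy, the limit exists in probability and does not depend on $\chi$. If the limit with sharp symmetric cut-offs exists almost surely, as in~\cite{DHLM,CL}, then it equals~\eqref{move}, because a radially decreasing $\chi$ is a mixture of such cut-offs.

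Let $\G_\La$ be the $\sigma$-algebra generated by $X_{\La^c}$ and $n=X(\La)$. We say that $P$ solves the \emph{canonical DLR equations} if, for every such $\La$, almost surely,
\begin{equation}\label{DLR}\tag{DLR}
P(X_\La\in dY\,|\,\G_\La)\ \propto\ \exp\big(-\beta(F_\La(Y)+\mathsf M_\La(Y,X))\big)\,\Bin_{\La,n}(dY).
\end{equation}

\subsection{The free energy functional}
Following Lebl\'e and Serfaty~\cite{LS}, we set
\[
\Fb(P):=\beta\W(P)+\Ee(P),\qquad f(\beta):=\inf_{\Pst}\Fb .
\]
Here $\Ee(P)$ is the relative entropy per unit volume with respect to the Poisson process $\Poi$ of intensity one, and $\W(P)\in(-\infty,+\infty]$ is the renormalized energy per unit volume. We define $\W$ by the explicit formula~\eqref{W}, and check in Appendix~\ref{app:elec} that it is the electric energy of~\cite{LS}. It is proven in~\cite{LS} that $\Fb$ has minimizers, that they describe the averaged microscopic behavior of the $N$-particle gas, and that $f$ determines the term of order $N$ in its free energy.

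\subsection{The order of the melting transition}
The function $f$ is concave, and the energy of any minimizer is a supergradient. A \emph{first-order transition} is a value of $\beta$ at which $f'$ jumps, and the size of the jump is the \emph{latent heat}.

The corresponding question for quantum electrons arises at zero temperature. Take $d=2$, $s=1$, let $\La$ be the disc of area $N$, and let $E_N(\beta)$ be the ground state energy of
\begin{equation}\label{HN}
\sum_{i=1}^N-\Delta_{x_i}+\beta F_\La(x_1,\dots,x_N)\qquad\text{on }\textstyle\bigwedge^NL^2(\La;\mathbb C^2),
\end{equation}
with Dirichlet boundary conditions. The coupling constant $\beta$ is proportional to the usual parameter $r_s$: by scaling, it corresponds to the density $\beta^{-2}$.

The order of the melting of the planar electron crystal has long been debated. For the classical gas, the Monte Carlo study~\cite{Maz} finds a weakly first-order transition. For the quantum gas, the transition is traditionally located at the crossing of the energy curves of a liquid and of a crystal~\cite{TC}, which would produce a corner. On the other hand, Jamei, Kivelson and Spivak~\cite{JKS}, following~\cite{SK}, predicted that no first-order transition can occur when $d-1\le s\le d$, because a mesoscopic mixture of the two phases would be better than either. They work with a phenomenological model, which assumes a finite surface tension and a non-zero coupling between the order parameter and the density. The simulations of~\cite{CCC} did not find a stable mixture of this kind.

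\subsection{Main statements}
\begin{theorem}[DLR variational principle]\label{th:VP}
Let $d\ge1$, $\max(d-2,0)\le s<d$ and $\beta>0$. A process $P\in\Pst$ minimizes $\Fb$ if and only if $\W(P)<\infty$ and $P$ solves~\eqref{DLR}.
\end{theorem}

Next, we prove the prediction of~\cite{JKS} for the particle system itself.

\begin{theorem}[No latent heat]\label{th:heat}
Let $d\ge2$ and $d-1\le s<d$. Then $f$ is continuously differentiable on $(0,\infty)$. For $\beta,\beta'$ in a compact subset of $(0,\infty)$ with $0<|\beta-\beta'|\le\hal$,
\begin{equation}\label{modulus}
|f'(\beta)-f'(\beta')|\le C\times\begin{cases}|\beta-\beta'|^{\frac{1-\alpha}{1+\alpha}}&\text{if }s>d-1,\\[2pt] \big|\log|\beta-\beta'|\big|^{-1/2}&\text{if }s=d-1.\end{cases}
\end{equation}
\end{theorem}

The two theorems together rule out the coexistence of phases with different energies.

\begin{corollary}
Let $d\ge2$, $d-1\le s<d$ and $\beta>0$. Every solution $P\in\Pst$ of~\eqref{DLR} with finite energy satisfies $\W(P)=f'(\beta)$ and $\Ee(P)=f(\beta)-\beta f'(\beta)$.
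\end{corollary}
\begin{proof}
By Theorem~\ref{th:VP}, $P$ is a minimizer. Hence $\W(P)$ is a supergradient of the differentiable function $f$.
\end{proof}

\begin{theorem}[Quantum electron gas]\label{th:quantum}
Let $d=2$ and $s=1$. The limit $e(\beta):=\lim_NE_N(\beta)/N$ exists, it is continuously differentiable on $(0,\infty)$, and $e'$ satisfies the second bound in~\eqref{modulus}. In particular, the ground state energy per unit area at density $\rho$, which is $\rho^2e(\rho^{-1/2})$, is a $C^1$ function of $\rho$.
\end{theorem}

\paragraph{Comments.}
\begin{enumerate}
\item Theorem~\ref{th:VP} assumes no bound on the number variance beyond what finite energy implies. Finite entropy is part of its conclusion.
\item A short-range gas at fixed density can have a differentiable free energy and still split into two phases of different densities. This cannot happen here, since finite energy forces every ergodic component to have intensity one.
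\item We do not prove that a crystal exists, and we do not describe the intermediate phases. Continuous transitions are not excluded. For $s<d-1$ the mechanism behind Theorem~\ref{th:heat} breaks down, and first-order transitions are believed to be possible~\cite{JKS}.
\end{enumerate}

\subsection{Related works}
For short-range interactions the variational principle is classical, see~\cite{Geo}. Solutions of the DLR equations were constructed in~\cite{DHLM} for the one-dimensional log-gas, in~\cite{DV,Lew22} for Riesz gases with $s>d-1$ and $s>d-2$ respectively, and in~\cite{Leb24} for the planar Coulomb gas. For the latter, the existence of a limiting process when $\beta\le2$ is proven in~\cite{BL}.

The earlier results closest to Theorem~\ref{th:VP} concern $d=1$, $s=0$. In~\cite{CL}, DLR solutions with number variance $O(\log^2R)$ are shown to be minimizers, and the converse is deduced from the uniqueness theorem of~\cite{EHL}. Assiotis~\cite{Ass} proves directly that there is only one stationary solution of finite energy, which also gives Theorem~\ref{th:VP} in that case. We are not aware of an earlier result for other values of $(d,s)$. Like these authors, we bound a boundary interaction on average. The tools are different: we work with the spectral measure, whose role for planar electric fields was identified in~\cite{SWY,HL}, and we cannot rely on uniqueness.

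The competitor used for Theorems~\ref{th:heat} and~\ref{th:quantum}, namely stripes carrying a charge that decays like the inverse distance to the interface, comes from~\cite{JKS}. The idea that a randomly placed cut of a Coulomb system has a cost controlled by positive-definiteness is due to Conlon--Lieb--Yau~\cite{CLY} and Graf--Schenker~\cite{GS}. The closest rigorous result that we know is that of Biskup, Chayes and Kivelson~\cite{BCK}, who exclude spontaneous magnetization in Ising models with a summable repulsion of exponent $d<s\le d+1$.

\subsection{Conventions}
We write $\hat\phi(k)=\int\phi(x)e^{-2i\pi k\cdot x}dx$ and $G_R(x):=e^{-\pi|x|^2/R^2}$. The centered ball of radius $R$ is $B_R$, and the centered half-open cube of side $R$ is $\square_R$. The law of $X_A$ under $P$ is $P_A$, and $\Ent$ is the relative entropy. The constants $C,c>0$ may change from line to line.

\subsection{Plan of the paper}
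\begin{itemize}
\item Section~\ref{sec:fourier} expresses the energy and the move functions through the spectral measure.
\item Sections~\ref{sec:VP}, \ref{sec:heat} and~\ref{sec:quantum} prove Theorems~\ref{th:VP}, \ref{th:heat} and~\ref{th:quantum} respectively.
\item Appendix~\ref{app} identifies $\W$ with the electric energy and computes the limit of $E_N/N$.
\end{itemize}

\section{The energy in Fourier variables, and consequences}\label{sec:fourier}
\subsection{Definition of the energy}
\paragraph{Splitting the kernel.} Let $\kappa:=2\pi^{s/2}/\Gamma(s/2)$ if $s>0$, and $\kappa:=1$ if $s=0$. Set
\begin{equation}\label{split}
g_0:=\kappa\int_0^1G_r\,\frac{dr}{r^{s+1}},\qquad g_1:=g-g_0,\qquad g_1^T:=\kappa\int_1^TG_r\,\frac{dr}{r^{s+1}}.
\end{equation}
The short-range part $g_0$ is positive and integrable, with Gaussian decay. The long-range part $g_1$ is smooth, and $g_1^T-g_1^T(0)\to g_1-g_1(0)$ as $T\to\infty$. The Fourier transform of $g_1^T$ increases to
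\[
\hat g_1(k):=\kappa\int_1^\infty e^{-\pi r^2|k|^2}r^{\alpha-1}dr .
\]
This function is radially decreasing, infinite at $0$, comparable to $|k|^{-\alpha}$ on $B_1$, and has Gaussian decay. For compactly supported measures, we write $D(\mu,\mu'):=\iint g_1(x-y)\,d\mu(x)d\mu'(y)$ and $D(\mu):=D(\mu,\mu)$. If $\mu$ has mass zero, or if $s>0$, then $D(\mu)=\int\hat g_1|\hat\mu|^2\ge0$.

\paragraph{Second moments.} Let $P\in\Pst$ satisfy $\E[X(B_1)^2]<\infty$, and put $\nu:=X-\Leb$. The \emph{pair measure} $\rho_P$ and the \emph{spectral measure} $S_P$ are the positive measures defined by
\[
\E\sum_{x\ne y\in X}\phi(x,y-x)=\iint\phi(x,z)\,dx\,\rho_P(dz),\qquad \E|\nu(\psi)|^2=\int|\hat\psi|^2dS_P,
\]
where the sum runs over pairs of distinct particles, and $\psi$ is Schwartz, or bounded with compact support; see~\cite[Ch.~8]{DVJ}. Both measures give mass at most $C\,\E[X(B_1)^2]$ to every unit ball. With $h_P:=\rho_P-\Leb$, we have
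\begin{equation}\label{parseval}
\int K\,dh_P=\int\hat K\,dS_P-K(0)
\end{equation}
for Schwartz functions $K$. By mollification, this also holds for continuous positive-definite $K$ with Gaussian decay. We define
\begin{equation}\label{W}
\W(P):=\hal\Big(\int g_0\,dh_P+\Ll(P)-g_1(0)\Big),\qquad\Ll(P):=\int\hat g_1\,dS_P,
\end{equation}
and $\W(P):=+\infty$ if $\E[X(B_1)^2]=\infty$. Clearly $\W$ is bounded below. Placing one uniform point in each cell of a randomly shifted unit grid gives $\rho_P\le\Leb$, $S_P\le C\min(|k|^2,1)\,dk$ and $\Ee(P)=1$. Hence $f(\beta)$ is finite.

\paragraph{Dominating functions.} Let $\m_a(k):=|k|^{-a}(1+|k|)^{a-d-1}$ and $\m:=\m_\alpha$. If $\W(P)<\infty$, then $S_P(\{0\})=0$ and
\begin{equation}\label{apriori}
\E[X(B_1)^2]+\int g_0\,d\rho_P+\int\m\,dS_P\le C(1+|\W(P)|).
\end{equation}
For $R\ge1$ and $0\le a<d$, we have
\begin{equation}\label{dom}
\eps_R(k):=R^\alpha(1+R|k|)^{-d-1}\le C\m(k),\qquad\int\m_a(p)\,\frac{R^d\,dp}{(1+R|k-p|)^{d+1}}\le C\m_a(k).
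\end{equation}
For the second bound, use $\m_a(p)\le C\m_a(k)$ when $|p|\ge|k|/2$. The remaining region contributes at most $CR^d(1+R|k|)^{-d-1}\min(|k|,1)^{d-a}\le C\m_a(k)$.

\subsection{Move functions and an entropic form of the DLR equations}\label{sec:move}
In this subsection and the next, $P\in\Pst$ has finite energy.

\begin{lemma}[Long-range potential]\label{lem:U}
There is a random function $U$ such that, for every ball $B$, both
\[
x\mapsto\int\big(g_1(x-y)-g_1(y)\big)\chi(y/R)\,d\nu(y)\qquad\text{and}\qquad x\mapsto g_1^T*\nu(x)-g_1^T*\nu(0)
\]
converge to $U$ in $L^2(P;C^1(B))$ as $R,T\to\infty$. Moreover, $\sup_{|x|\le L}\E[U(x)^2]=o(L^\alpha)$.
\end{lemma}
\begin{proof}
Let $a\ne0$ be a multi-index. The Fourier transform of $\partial^ag_1$ is $(2i\pi k)^a\hat g_1$, which is bounded by $C\m_{\alpha/2}$ because $\alpha\le2$. By~\eqref{dom}, the Fourier transforms of $\partial^ag_1(x-\cdot)\chi(\cdot/R)$ and of $\partial^ag_1^T(x-\cdot)$ are bounded by $C\m_{\alpha/2}$ as well, and they have the same limit at every $k\ne0$. Since $\m_{\alpha/2}^2\le\m\in L^1(S_P)$, the derivatives of order $a$ of the two families converge in $L^2(P\otimes\Leb_B)$ to a common limit. Both families vanish at $0$, so Sobolev's inequality gives the first claim. For $|x|\le L$,
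\[
\E[U(x)^2]=\int|e^{2i\pi k\cdot x}-1|^2\hat g_1^2\,dS_P\le CL^\alpha\int\min\big(1,(L|k|)^{-\alpha}\big)\,\hat g_1\,dS_P=o(L^\alpha).\qedhere
\]
\end{proof}

The contribution of $g_0$ to~\eqref{move} converges absolutely, so the lemma shows that $\mathsf M_\La$ exists. The cost of replacing $X_\La$ by $Y$ is $\Delta(Y,X):=F_\La(Y)-F_\La(X_\La)+\mathsf M_\La(Y,X)$. Since $Y-X_\La$ has mass zero, the interaction with the background through $g_0$ and the diagonal terms of $g_1$ cancel. Writing $U(\mu):=\int U\,d\mu$, we get
\begin{equation}\label{Delta}
\Delta(Y,X)=H(Y,X)-H(X_\La,X)+U(Y-X_\La)+\hal D(Y-X_\La),
\end{equation}
where $H(Y,X):=\hal\sum_{y\ne y'\in Y}g_0(y-y')+\sum_{y\in Y,\,x\in X_{\La^c}}g_0(y-x)$. Abbreviate $\Bin:=\Bin_{\La,n}$ and let
\[
Z_\La:=\int e^{-\beta\Delta(Y,X)}\Bin(dY),\qquad q^*(X,Y):=\frac{e^{-\beta\Delta(Y,X)}}{Z_\La},\qquad I_\La:=\E\,\Ent\big(P(X_\La\in\cdot\,|\G_\La)\,\big|\,\Bin\big).
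\]
Thus $q^*$ is the density of the kernel in~\eqref{DLR}. It is $\G_\La$-measurable in $X$, since the terms involving $X_\La$ cancel in the ratio.

\begin{lemma}\label{lem:entropic}
The random variables $\int|\Delta|\,d\Bin$, $\log Z_\La$ and $\sup_Y\log q^*$ are integrable. Moreover, $I_\La\ge-\E\log Z_\La$, with equality if and only if~\eqref{DLR} holds in $\La$.
\end{lemma}
\begin{proof}
Let $B$ be a ball containing $\La$. By~\eqref{Delta}, we have $\Delta\ge-A$ with $A:=H(X_\La,X)+Cn\sup_B|\nabla U|$. We also have $\int|\Delta|\,d\Bin\le A+Cn^2+Cn\int_\La g_0*X$. These bounds are integrable by~\eqref{apriori} and Lemma~\ref{lem:U}. Jensen's inequality gives $-\beta\int\Delta\,d\Bin\le\log Z_\La\le\beta A$, and $0\le\sup_Y\log q^*\le\beta A-\log Z_\La$. Finally, $q^*(X,X_\La)=1/Z_\La$, so that
\[
\E\,\Ent\big(P(X_\La\in\cdot\,|\G_\La)\,\big|\,q^*\Bin\big)=I_\La+\E\log Z_\La.\qedhere
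\]
\end{proof}

\subsection{Energy and entropy in a large ball}
\begin{lemma}\label{lem:ball}
Let $\La=B_L$, $N:=|\La|$ and $n:=X(\La)$. Let $\uu$ be the uniform probability measure on $\La$, and $a:=X_\La-n\uu$. As $L\to\infty$,
\[
\E(n-N)^2=o(L^{2d-\alpha}),\qquad\E\,U(a)=N\Ll(P)+o(N),\qquad\E\,D(a)=N\Ll(P)+o(N).
\]
\end{lemma}
\begin{proof}
Write $\hat\uu(k)=\bb(Lk)$. The function $\bb$ is real and even, $\bb(0)=1$, and $|\bb|+|\nabla\bb|\le C(1+|k|)^{-(d+1)/2}$. Hence $\E(n-N)^2\le CL^{2d-\alpha}\int\eps_L\,dS_P$. Since $\eps_L\to0$ away from $0$, the first claim follows from~\eqref{dom}.

Next, $\E\int g_1^T*\nu\,da=N\int\hat g_1^T(k)(1-\bb(Lk)^2)\,dS_P(k)$. Letting $T\to\infty$ and then $L\to\infty$ gives the second claim.

For the third one, note that $\hat a(p)=\int_\La(e^{-2i\pi p\cdot x}-\bb(Lp))\,d\nu(x)$. Therefore
\[
\E\,D(a)=N\int A_L\,dS_P,\qquad A_L(k):=N\int\hat g_1(p)\big(\bb(Lk+Lp)-\bb(Lk)\bb(Lp)\big)^2dp .
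\]
It suffices to show that $A_L\le C\m$ and that $A_L(k)\to\hat g_1(k)$ for $k\ne0$. When $|p|\le1/L$, the difference in brackets is $O(L|p|(1+L|k|)^{-(d+1)/2})$, so this region contributes $O(\eps_L(k))$. Also, $N\bb(Lk)^2\int_{|p|>1/L}\hat g_1(p)\bb(Lp)^2dp=O(\eps_L(k))$. By the triangle inequality in $L^2$, we may thus replace $A_L(k)$ by $\int_{|p|>1/L}\hat g_1(p)\,N\bb(Lk+Lp)^2dp$. Put $r:=\min(|k|,1)$.
\begin{itemize}
\item The region $1/L<|p|<|k|/2$ contributes at most $CL^d(1+L|k|)^{-d-1}r^s\log(2+Lr)$. This is bounded by $C\m(k)$ and tends to $0$.
\item The function $N\bb(L\,\cdot)^2$ is an approximate identity of mass one. Hence the region $|p|\ge|k|/2$ contributes at most $\hat g_1(k/2)\le C\m(k)$, and its contribution tends to $\hat g_1(k)$.\qedhere
\end{itemize}
\end{proof}

We will also use two classical properties of the entropy. For every $P\in\Pst$ and every bounded set $A$ with negligible boundary,
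\begin{equation}\label{entropy}
\Ent(P_A|\Poi_A)\le|A|\,\Ee(P),\qquad\lim_{L\to\infty}|B_L|^{-1}\Ent(P_{B_L}|\Poi_{B_L})=\Ee(P).
\end{equation}
When $A$ is a union of cells of a grid, the first one follows from the chain rule in lexicographic order, since conditioning on the whole past can only increase each term; see~\cite[Ch.~15]{Geo}. The general case follows by monotonicity. The second one then follows from super-additivity, by packing $B_L$ with large cubes.

\section{The DLR variational principle}\label{sec:VP}
\subsubsection*{Strategy of the proof}
To show that a DLR solution is a minimizer, we replace its configuration in a large ball by a sample of another process, after adjusting the number of points. The shape matters: in the Coulomb case, the first estimate of Lemma~\ref{lem:ball} can fail for cubes. For the converse, we follow the classical idea of resampling many small sets at once. Each set is resampled with a small probability $p$, so that the long-range interaction between different moves is of order $p^2$.

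\subsection{DLR solutions are minimizers}\label{sec:DLRmin}
Let $P\in\Pst$ have finite energy and solve~\eqref{DLR}, and let $Q\in\Pst$ satisfy $\Fb(Q)<\infty$. We show that $\Fb(P)\le\Fb(Q)$. We keep the notation of Lemma~\ref{lem:ball}.

Let $X\sim P$ and $X'\sim Q$ be independent, and put $n':=X'(\La)$ and $t:=|n-n'|$. Build $Y$ from $X'_\La$ by adding $t$ independent uniform points if $n'\le n$, and by deleting $t$ uniformly chosen points otherwise. Then $Y$ has $n$ points. By Lemma~\ref{lem:ball},
\begin{equation}\label{t}
\|t\|_2=o(L^{d-\alpha/2}).
\end{equation}

\paragraph{Step 1: entropy.} Let $\pi_n$ be the law of $Y$ given $X$. For fixed $n$, the operation $X'_\La\mapsto Y$ is a Markov kernel which sends $\Poi_\La$ to $\Bin_{\La,n}$. Hence $\Ent(\pi_n|\Bin_{\La,n})\le\Ent(Q_\La|\Poi_\La)\le N\Ee(Q)$. By Lemma~\ref{lem:entropic} and the finite-volume Gibbs variational principle,
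\[
I_\La=-\E\log Z_\La\le N\Ee(Q)+\beta\,\E\Delta(Y,X).
\]
The chain rule and convexity give $\Ent(P_\La|\Poi_\La)\le I_\La-\E\log(e^{-N}N^n/n!)$. By Stirling's formula, the last term is at most $\E[(n-N)^2/N+\log(n+1)+1]=o(N)$. Thus
\begin{equation}\label{step1}
\Ent(P_\La|\Poi_\La)\le N\Ee(Q)+\beta\,\E\Delta(Y,X)+o(N).
\end{equation}

\paragraph{Step 2: short-range energy.} Let $\Sigma:=\int_\La g_0*X_{\La^c}$. Then $\E\Sigma=\int_\La\int_{\La^c}g_0(x-y)\,dxdy=o(N)$ and $\|\Sigma\|_2\le CN$. By independence, $\E H(X'_\La,X)\le\frac N2\int g_0\,d\rho_Q+\E\Sigma$. Deleting points decreases $H$. The added points contribute at most $N^{-1}\E[t(Cn'+Ct+\Sigma)]$, which is $o(N)$ by~\eqref{t}. Finally, $\E H(X_\La,X)\ge\frac N2\int g_0\,d\rho_P$. Hence
\begin{equation}\label{step2}
\E[H(Y,X)-H(X_\La,X)]\le\frac N2\int g_0\,d(h_Q-h_P)+o(N).
\end{equation}

\paragraph{Step 3: long-range energy.} Let $a':=X'_\La-n'\uu$ and $b:=Y-n\uu$, so that $Y-X_\La=b-a$. Given $(X,X')$, the mean of $b$ is $\zeta a'$, where $\zeta:=n/n'$ if $n<n'$ and $\zeta:=1$ otherwise. The remaining randomness comes from $t$ Dirac masses, sampled independently or without replacement. Thus
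\begin{equation}\label{var}
\E[D(b-\zeta a')\,|\,X,X']\le t\sup_{x,y\in\La}D(\delta_x-\delta_y)\le Ct\log L .
\end{equation}
The right-hand side has expectation $o(N)$. It follows that
\[
\E\big[U(b-a)+\hal D(b-a)\big]\le\E\big[\zeta\big(U(a')-D(a,a')\big)\big]-\E U(a)+\hal\E D(a)+\hal\E D(a')+o(N).
\]
By Lemma~\ref{lem:ball}, the last three expectations add up to $\frac N2(\Ll(Q)-\Ll(P))+o(N)$.

Since $a'$ is centered and independent of $X$, the first expectation vanishes if $\zeta$ is replaced by $1$. This replacement creates two errors. We have $1-\zeta\le t/n'$, and $a'$ has total variation at most $2n'$. So independence,~\eqref{t} and Lemma~\ref{lem:U} give
\[
\E[(1-\zeta)|U(a')|]\le2\|t\|_2\sup_{x\in\La}\|U(x)\|_2=o(N).
\]
Independence also gives $\E[D(a,a')^2]\le\E D(a)\,\E D(a')=O(N^2)$. Since $\|1-\zeta\|_2\to0$, we get $\E[(1-\zeta)|D(a,a')|]=o(N)$.

\paragraph{Step 4: conclusion.} By~\eqref{Delta},~\eqref{step2} and Step 3, $\E\Delta(Y,X)\le N(\W(Q)-\W(P))+o(N)$. Insert this in~\eqref{step1}, divide by $N$ and use~\eqref{entropy}. We obtain $\Fb(P)\le\Fb(Q)$.\qed

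\subsection{Minimizers are DLR solutions}
Let $P$ minimize $\Fb$, so that its energy and entropy are finite. Fix $\La$, and take $R$ such that $\La\subset\square_R$. Let $\G^R$ be generated by $n=X(\La)$ and $X_{\square_R\setminus\La}$, and define $I^R$ like $I_\La$, with $\G^R$ in place of $\G_\La$. Then $I^R\le\Ent(P_{\square_R}|\Poi_{\square_R})<\infty$. Moreover $I^R\uparrow I_\La$ as $R\to\infty$, by continuity of the relative entropy along increasing $\sigma$-algebras.

Let $q(X,Y)$ be a bounded function which is $\G^R$-measurable in $X$ and is a probability density in $Y$ with respect to $\Bin$. Write $\bar\E:=\E\int\cdot\ \Bin(dY)$. We claim that
\begin{equation}\label{claim}
I^R\le\bar\E[q\log q]+\beta\,\bar\E[q\Delta].
\end{equation}

Given $X$, sample independently, for each $z\in R\Z^d$, a configuration $Y_z$ in $\La+z$ from the translate of the kernel $q\,\Bin$. Put $\mu_z:=Y_z-X_{\La+z}$. Let $(\sigma_z)$ be independent Bernoulli variables of parameter $p$, and $X^p:=X+\sum_z\sigma_z\mu_z$. Shifting $X^p$ by a uniform vector of $\square_R$ gives a process $P^p\in\Pst$.

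\paragraph{Step 1: entropy.} Let $B$ be a union of $M$ cells $\square_R+z$. Fix $\sigma$, and suppose that $M'$ of these cells have $\sigma_z=1$. Consider the following data: the numbers of points in the $M'$ selected sets $\La+z$, and the configuration in the rest of $B$. They are the same for $X$ and for $X^p$. Conditionally on them, the Poisson process is a product of binomial processes in the selected sets. The mean conditional relative entropy with respect to this product equals $M'\bar\E[q\log q]$ for $X^p$. It is at least $M'I^R$ for $X$, by super-additivity and because the data contain each relevant translate of $\G^R$.

By the chain rule and convexity in $\sigma$, the relative entropy of $X^p_B$ exceeds that of $X_B$ by at most $pM(\bar\E[q\log q]-I^R)$. Using convexity in the shift and letting $B$ grow, we get
\begin{equation}\label{entp}
\Ee(P^p)\le\Ee(P)+pR^{-d}\big(\bar\E[q\log q]-I^R\big).
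\end{equation}

\paragraph{Step 2: energy.} The quantity $\hal\int g_0\,d\rho_{P^p}$ is a polynomial of degree two in $p$. Its coefficients are finite because $q$ is bounded, and the coefficient of $p$ is $R^{-d}\E[H(Y_0,X)-H(X_\La,X)]$.

For the long-range part, let $S'$ be the spectral measure of the randomly shifted signed measure $\sum_z\mu_z$. Expanding the square gives
\[
\int\hat g_1^TdS_{P^p}=\int\hat g_1^TdS_P+\frac{2p}{R^d}\,\E\!\int g_1^T*\nu\,d\mu_0+\frac{p-p^2}{R^d}\,\E\!\int\hat g_1^T|\hat\mu_0|^2+p^2\!\int\hat g_1^TdS'.
\]
Join the points of $X_{\La+z}$ to those of $Y_z$ by segments, in lexicographic order. This writes $\sum_z\mu_z$ as the divergence of a vector-valued measure, which is stationary after the shift and has locally square-integrable variation. Hence $S'\le C|k|^2S''$, where $S''$ is a measure with uniformly bounded mass on unit balls. As $\alpha\le2$, the last integral is bounded uniformly in $T$. We let $T\to\infty$ and use Lemma~\ref{lem:U} and~\eqref{Delta} to obtain
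\[
\W(P^p)=\W(P)+pR^{-d}\,\bar\E[q\Delta]+O(p^2).
\]
Combine this with~\eqref{entp} and $\Fb(P^p)\ge\Fb(P)$. Letting $p\to0$ proves~\eqref{claim}.

\paragraph{Step 3: conclusion.} Suppose that $q$ is bounded but only $\G_\La$-measurable. We apply~\eqref{claim} to its conditional expectation given $\G^R$ and let $R\to\infty$. Martingale convergence and $\bar\E|\Delta|<\infty$ give $I_\La\le\bar\E[q\log q]+\beta\bar\E[q\Delta]$.

Now take $q_K:=\min(q^*,K)+1-\int\min(q^*,K)\,d\Bin$. Then $q_K\le q^*+1$ and $q_K\to q^*$ as $K\to\infty$. By Lemma~\ref{lem:entropic}, the functions $(q^*+1)\log(q^*+1)$ and $\beta q^*\Delta=-q^*\log(q^*Z_\La)$ are $\bar\E$-integrable. Dominated convergence yields
\[
I_\La\le\bar\E[q^*(\log q^*+\beta\Delta)]=-\E\log Z_\La .
\]
By Lemma~\ref{lem:entropic},~\eqref{DLR} holds in $\La$. This completes the proof of Theorem~\ref{th:VP}.\qed

\section{Absence of latent heat}\label{sec:heat}
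From now on $d\ge2$ and $d-1\le s<d$, so that $s\ge1$ and $\alpha\le1$. Constants may depend on a compact set containing $\beta$ and on an upper bound for the energies of the processes involved. Such a bound holds whenever $\Fb(P)\le f(\beta)+1$, because $\Ee\ge0$. The main step is the following.

\begin{proposition}\label{prop:main}
Let $L\ge4$, and let $P^+,P^-\in\Pst$ satisfy $\Fb(P^\pm)\le f(\beta)+1/L$. Then
\begin{equation}\label{gap}
|\W(P^+)-\W(P^-)|\le C\times\begin{cases}L^{-(1-\alpha)/2}&\text{if }\alpha<1,\\(\log L)^{-1/2}&\text{if }\alpha=1.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:heat}]
By the proposition, $\W$ has the same limit $\mathsf w(\beta)$ along all minimizing sequences of $\Fb$. This limit is a supergradient of $f$ at $\beta$. Let $\delta:=|\mathsf w(\beta)-\mathsf w(\beta')|$, which is bounded. Along a minimizing sequence for $\beta'$, the functional $\Fb$ tends to
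\[
f(\beta')+(\beta-\beta')\mathsf w(\beta')\le f(\beta)+|\beta-\beta'|\,\delta .
\]
If $\delta>0$ and $|\beta-\beta'|$ is small, we apply~\eqref{gap} with $1/L=2|\beta-\beta'|\delta$. Solving for $\delta$ gives~\eqref{modulus} with $\mathsf w$ in place of $f'$. A concave function with a continuous supergradient is $C^1$.
\end{proof}

\subsubsection*{Strategy of the proof}
We fill alternating slabs of width about $L$ with independent copies of $P^+$ and $P^-$. Then we compress one family of slabs and dilate the other. The interfaces cost $O(1/L)$ per unit volume. If the two energies differ, the deformation gains a multiple of $L^{-\alpha}$ when $\alpha<1$, and of $(\log L)/L$ when $\alpha=1$.

The difficulty is that nothing is known about the correlations of $P^\pm$. We deal with it by choosing both the direction and the scale of the slabs at random. The random direction turns the whole construction into a radial modification of the kernel. The random scale makes this modification smooth, and its law is chosen so that the main term has a sign.

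\subsection{Radial modifications of the kernel}
For $\gamma\in C^\infty(0,\infty)$, let $[\gamma](r):=\max_{0\le i\le d+1}|(r\partial_r)^i\gamma(r)|$. We call $\gamma$ a \emph{symbol} if $[\gamma]$ is bounded, and we identify it with $z\mapsto\gamma(|z|)$. Let $(\psi_j)_{j\ge0}$ be a smooth dyadic partition of unity, with $\psi_0$ supported in $B_2$ and $\psi_j$ in $\{2^{j-1}\le|z|\le2^{j+1}\}$. For $P$ of finite energy, set
\[
\langle\gamma\rangle_P:=\sum_{j\ge0}\int g\gamma\psi_j\,dh_P,\qquad\e_0(P):=\int_{B_2}g\,d(\rho_P+\Leb),\qquad\e_j(P):=\int\eps_{2^j}\,dS_P\quad(j\ge1).
\]
For $j\ge1$, the function $g\gamma\psi_j$ vanishes at $0$, and integration by parts bounds its Fourier transform by $C\eps_{2^j}\sup_{\operatorname{supp}\psi_j}[\gamma]$. By~\eqref{parseval} and by summing a geometric series,
\begin{equation}\label{symbol}
\Big|\int g\gamma\psi_j\,dh_P\Big|\le C\e_j\sup_{\operatorname{supp}\psi_j}[\gamma]\quad(j\ge0),\qquad\sum_{i\ge j}\e_i\le C\int\frac{|k|^{-\alpha}\,dS_P(k)}{(1+2^j|k|)^{s+1}}\quad(j\ge1).
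\end{equation}
In particular $\sum_j\e_j\le C$, by~\eqref{apriori}. It follows that $\langle\gamma_R\rangle_P\to\langle\gamma\rangle_P$ whenever $\gamma_R\to\gamma$ pointwise and $[\gamma_R]$ is uniformly bounded. If $\gamma$ has Gaussian decay, then $\langle\gamma\rangle_P=\int g\gamma\,dh_P$.

By~\eqref{parseval}, $\int gG_R\,dh_P=\int g_0G_R\,dh_P+\int\hat g_1*\hat G_R\,dS_P-g_1(0)$. For any $P\in\Pst$ with locally finite second moments, Fatou's lemma gives
\begin{equation}\label{fatou}
2\W(P)\le\liminf_{R\to\infty}\int gG_R\,dh_P .
\end{equation}
If $\W(P)<\infty$, then~\eqref{dom} allows dominated convergence, and $\langle1\rangle_P=2\W(P)$.

Let $\theta$ be uniform on the unit sphere, and define
\[
\vartheta(r):=(1+\tfrac r2)e^{-r},\qquad\gamma_L(r):=\E\,\vartheta(r|\theta_1|/L),\qquad\Sigma_P(\delta):=\int_{|k|\le\delta}|k|^{-\alpha}dS_P(k).
\]

\begin{lemma}[Cost of the cuts]\label{lem:cut}
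For $L\ge1$ and $P$ of finite energy, $\langle\gamma_L\rangle_P\le2\W(P)+C/L-c\,\Sigma_P(c/L)$.
\end{lemma}
\begin{proof}
The function
\[
p(z):=\frac{1-\vartheta(|z|)}{|z|}=\int_0^1e^{-v|z|}dv-\hal e^{-|z|}
\]
takes values in $[0,1]$. It is positive-definite. Indeed, the Fourier transform of $e^{-v|z|}$ is $c_dv(v^2+4\pi^2|k|^2)^{-(d+1)/2}$, which for $v\le1$ is at least $v$ times that of $e^{-|z|}$.

Write $|z|^{1-s}=q_0+q_1$, with $q_0\ge0$ integrable and rapidly decaying, and $q_1$ continuous and positive-definite. If $s=1$, take $q_1=1$. Otherwise, use~\eqref{split} with exponent $s-1$. For $\ell\ge1$,
\[
g\,(1-\vartheta(\cdot/\ell))=K_0+K_1,\qquad K_i:=\ell^{-1}q_i\,p(\cdot/\ell).
\]
Since $K_0\ge0$ and $h_P\ge-\Leb$, we have $\int K_0\,dh_P\ge-C/\ell$. The kernel $K_1$ is positive-definite, and $K_1(0)\le C/\ell$. Moreover $\|g-K_1\|_{L^1}\le C\ell^\alpha$. Thus $\hat K_1$ is continuous away from $0$, and $\hat K_1(k)\ge c|k|^{-\alpha}$ for $|k|\le c/\ell$. Applying~\eqref{parseval} to $K_1G_R$ and using Fatou's lemma, we get
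\[
\langle1-\vartheta(\cdot/\ell)\rangle_P\ge-C/\ell+c\,\Sigma_P(c/\ell).
\]
Take $\ell=L/|\theta_1|$ and average over $\theta$, keeping the last term only when $|\theta_1|\ge\hal$.
\end{proof}

\subsection{The striped process}\label{sec:stripes}
Let $P^\pm\in\Pst$ have finite energy, and let $L\ge4$. The construction depends on two functions on $\R$.
\begin{itemize}
\item A weight $w$ with values in $[0,1]$, equal to $1$ on $[1,L-1]$ and to $0$ outside $[-1,L+1]$, such that $\sum_{j\in\Z}w(\cdot-jL)=1$. For the classical gas we take $w=\mathbf 1_{[0,L)}$. A smooth weight is used in Section~\ref{sec:quantum}.
\item A finite sum $\ph(\tau)=\sum_{n\ge1\text{ odd}}\ph_n\sin(\pi n\tau/L)$ with $|\ph|\le\hal$. We let $u$ be the primitive of $-\ph$ with mean zero, so that $u(\tau+L)=-u(\tau)$.
\end{itemize}
We set
\[
\bar\ph:=\frac1L\int_0^L\ph,\qquad\|\ph\|^2:=\frac1L\int_0^L\ph^2,\qquad\Nn(\ph):=\sum_n\Big(\frac Ln\Big)^\alpha\ph_n^2 .
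\]
Take three independent \emph{parameters}: $\theta$ uniform on the sphere, $\tau_0$ uniform on $[0,2L)$, and $\xi$ with density $\hal\xi^2e^{-\xi}$ on $(0,\infty)$. A direct computation gives
\begin{equation}\label{polya}
\E(1-r/\xi)_+=\vartheta(r).
\end{equation}
Define
\[
\tau(x):=\frac{x\cdot\theta}\xi+\tau_0,\qquad\Phi(x):=x+\xi\,u(\tau(x))\,\theta .
\]
The map $\Phi$ is a diffeomorphism, with Jacobian $J=1-\ph(\tau(x))\in[\frac12,\frac32]$.

Let $(X_j)_{j\in\Z}$ be independent, with law $P^+$ for even $j$ and $P^-$ for odd $j$. Keep each point $x\in X_j$ independently with probability $w_j(x):=w(\tau(x)-jL)$, and let $Y$ be the union of the points that are kept. The \emph{striped process} $P'$ is the law of $\Phi(Y)$. It is stationary, because a translation amounts to a shift of $\tau_0$.

For fixed $x,\theta,\xi$, the variable $\tau(x)$ is uniform modulo $2L$. So, for every $2L$-periodic function $\Psi$ and every bounded Borel set $A$,
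\begin{equation}\label{transport}
\E_{\tau_0}\int\mathbf 1_A(\Phi(x))\Psi(\tau(x))\,dx=\frac1{2L}\int_0^{2L}\!\Psi(\tau)\int\mathbf 1_A(x+\xi u(\tau)\theta)\,dx\,d\tau=\frac{|A|}{2L}\int_0^{2L}\!\Psi .
\end{equation}
In particular, $P'$ has intensity one.

\begin{lemma}[Entropy of the stripes]\label{lem:ent}
If $w=\mathbf 1_{[0,L)}$, then $\Ee(P')\le\hal(\Ee(P^+)+\Ee(P^-))+\|\ph\|^2$.
\end{lemma}
\begin{proof}
Fix the parameters and a cube $B$, and let $A:=\Phi^{-1}(B)$. The process $\Poi_B$ is the image by $\Phi$ of the Poisson process of intensity $J$ on $A$, and $Y$ has intensity one. Hence
\[
\Ent(\Phi(Y)_B|\Poi_B)=\Ent(Y_A|\Poi_A)+\int_A(J-1-\log J),
\]
and $J-1-\log J\le\ph(\tau(x))^2$. By independence of the slabs and~\eqref{entropy}, the first term is at most $|A^+|\Ee(P^+)+|A^-|\Ee(P^-)$, where $A^\pm$ are the parts of $A$ in the even and odd slabs. Average over the parameters, using convexity and~\eqref{transport}, and divide by $|B|$.
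\end{proof}

\begin{lemma}[Energy of the stripes]\label{lem:en}
With $\W^\pm:=\W(P^\pm)$, we have
\begin{multline}\label{en}
\W(P')\le\hal\liminf_{R\to\infty}\int gG_R\,dh_{P'}\le\frac{\W^++\W^-}2+\frac s{2d}\,\bar\ph\,(\W^+-\W^-)-c\sum_\pm\Sigma_{P^\pm}(c/L)\\
+C\Big(\frac1L+\|\ph\|^2+\Nn(\ph)\Big)+C\|\ph\|\sum_\pm\sum_{j\ge0}\min\Big(\frac{2^j}L,1\Big)^{1/2}\e_j(P^\pm).
\end{multline}
\end{lemma}
\begin{proof}
\emph{Step 1: the pair measure.} Given the parameters, the second factorial moment measure of $Y$, in the variables $(x,z)=(x,y-x)$, is
\[
dx\,dz+\sum_jw_j(x)w_j(x+z)\,dx\,h_j(dz),
\]
where $h_j=h_{P^\pm}$ according to the parity of $j$. Put $\theta_1:=\theta\cdot z/|z|$, $t:=|z|\theta_1/\xi$ and $\ph^t(\tau):=\int_0^1\ph(\tau+vt)\,dv$. If $\tau(x)=\tau+jL$, then
\[
|\Phi(x+z)-\Phi(x)|=\lambda_\pm|z|,\qquad\lambda_\pm^2:=1-\theta_1^2+\theta_1^2(1\mp\ph^t(\tau))^2\in[\tfrac14,\tfrac94],
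\]
with the upper sign for even $j$. In view of~\eqref{transport}, $P'$ has locally finite second moments, so the first inequality in~\eqref{en} is~\eqref{fatou}. We also obtain
\begin{equation}\label{pair}
\int gG_R\,dh_{P'}=M_R+\hal\sum_\pm\langle\gamma_R^\pm\rangle_{P^\pm},\qquad M_R:=\E\int(gG_R)(\Phi(z)-\Phi(0))\,dz-\int gG_R .
\end{equation}
Here $\gamma_R^\pm(r):=\E_\xi\,B^\pm(r/\xi,r/R)$, and
\[
B^\pm(\varrho,y):=\E_\theta\,\frac1L\int_\R w(\tau)w(\tau+t)\,\lambda_\pm^{-s}e^{-\pi\lambda_\pm^2y^2}d\tau,\qquad t=\varrho\theta_1 .
\]

\emph{Step 2: the mean charge.} Let $V:=u\circ(\mathrm{Id}+u)^{-1}$, which is $2L$-periodic. The image of $\Leb$ by $\Phi$ has density $1-V'(\tau(x))$. By~\eqref{transport}, $M_R$ is the integral of $gG_R$ against the covariance function of this density. If $(c_n)$ are the Fourier coefficients of $V'$, then
\[
M_R=\sum_{n\ne0}|c_n|^2\,\E\,\widehat{gG_R}\Big(\frac{n\theta}{2\xi L}\Big)\le C\sum_{n\ne0}\Big(\frac L{|n|}\Big)^\alpha|c_n|^2=\frac{C'}L\int_0^{2L}\!\!\int_\R\frac{|V(y)-V(y')|^2}{|y-y'|^{3-\alpha}}\,dy'dy .
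\]
We used the bound $\hat g*\hat G_R\le C|k|^{-\alpha}$, which is proven like~\eqref{dom}. The map $\mathrm{Id}+u$ is bi-Lipschitz with constant $2$. So, up to a constant factor, we may replace $V$ by $u$ in the double integral. Reading the last identity backwards gives $M_R\le C\Nn(\ph)$.

\emph{Step 3: expansion of $B^\pm(\varrho,0)$.} We have $\lambda_\pm^{-s}=1\pm s\theta_1^2\ph^t+O((\ph^t)^2)$, and we integrate the three terms against $L^{-1}w(\tau)w(\tau+t)$.
\begin{itemize}
\item The constant gives $(1-|t|/L)_++O(1/L)$.
\item The quadratic term gives $O(\|\ph\|^2)$, by Jensen's inequality and periodicity.
\item For the linear term, write
\[
\int w(\tau)w(\tau+t)\ph^t(\tau)\,d\tau=\int\ph(\sigma)\int_0^1w(\sigma-vt)\,w(\sigma+(1-v)t)\,dv\,d\sigma .
\]
The inner integral lies in $[0,1]$. It vanishes for $\sigma\notin[-1,L+1]$ and equals $1$ for $\sigma\in[1+|t|,L-1-|t|]$. By the Cauchy--Schwarz inequality, the whole expression differs from $L\bar\ph$ by at most $C\|\ph\|\sqrt{L\min(1+|t|,L)}$.
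\end{itemize}
Since $\E\theta_1^2=1/d$, we conclude that
\[
B^\pm(\varrho,0)=\E\Big(1-\frac{\varrho|\theta_1|}L\Big)_+\pm\frac sd\bar\ph+O(\Omega(\varrho)),\qquad\Omega(\varrho):=\frac1L+\|\ph\|^2+\|\ph\|\min\Big(\frac{1+\varrho}L,1\Big)^{1/2}.
\]

\emph{Step 4: averaging over the scale.} Let $\varpi(\xi):=\hal\xi^3e^{-\xi}$. For any bounded measurable function $B$,
\[
\E\,B(r/\xi)=\int_0^\infty B(\varrho)\,\varpi(r/\varrho)\,\frac{d\varrho}\varrho,\qquad\text{so that}\qquad(r\partial_r)^i\,\E\,B(r/\xi)=\int_0^\infty B(r/\xi)\,(\xi\partial_\xi)^i\varpi(\xi)\,\frac{d\xi}\xi .
\]
No regularity of $B$ is needed. The functions $(y\partial_y)^iB^\pm(\varrho,y)$ are bounded, so $[\gamma_R^\pm]$ is bounded uniformly in $R$. Therefore $\langle\gamma_R^\pm\rangle_{P^\pm}\to\langle\gamma^\pm\rangle_{P^\pm}$, where $\gamma^\pm(r):=\E\,B^\pm(r/\xi,0)$. By Step 3,~\eqref{polya} and the bound $\Omega(r/\xi)\le(1+\xi^{-1/2})\Omega(r)$,
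\[
\gamma^\pm=\gamma_L\pm\frac sd\bar\ph+\tilde\gamma^\pm,\qquad[\tilde\gamma^\pm]\le C\Omega .
\]
Apply Lemma~\ref{lem:cut} to the first term, $\langle1\rangle_{P^\pm}=2\W^\pm$ to the second, and~\eqref{symbol} to the third. Together with~\eqref{pair} and Step 2, this gives~\eqref{en}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}\label{sec:proofmain}
We use the inequality $\Fb(P')\ge f(\beta)$ twice.

\paragraph{Step 1: near-minimizers have little energy at large scales.} Suppose that $\Fb(P)\le f(\beta)+\eta$, with $\eta\le1$. Apply Lemmas~\ref{lem:ent} and~\ref{lem:en} with $P^+=P^-=P$, $\ph=0$ and an arbitrary width $\ell\ge4$. We get $\Sigma_P(c/\ell)\le C(1/\ell+\eta)$. With~\eqref{apriori}, this gives $\Sigma_P(\delta)\le C(\delta+\eta)$ for all $\delta\le1$. Since $s+1\ge2$, the second bound in~\eqref{symbol} yields
\[
\sum_{i\ge j}\e_i(P)\le C\sum_{l=0}^j4^{-l}\Sigma_P(2^{l-j})+C4^{-j}\le C(2^{-j}+\eta).
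\]
Taking $\eta=1/L$, we deduce that $\sum_j\min(2^j/L,1)^{1/2}\e_j(P^\pm)\le CL^{-1/2}$. The last term of~\eqref{en} is thus at most $C(1/L+\|\ph\|^2)$.

\paragraph{Step 2: transferring charge.} Label the two processes so that $\W^+\le\W^-$. By Step 1 and Lemmas~\ref{lem:ent} and~\ref{lem:en}, the inequality $\Fb(P')\ge f(\beta)$ becomes
\begin{equation}\label{key}
\bar\ph\;|\W^+-\W^-|\le C\Big(\frac1L+\|\ph\|^2+\Nn(\ph)\Big).
\end{equation}
We choose
\begin{equation}\label{choice}
\ph(\tau):=\frac{\sin(\pi\tau/L)}{2L^{(1+\alpha)/2}}\quad\text{if }\alpha<1,\qquad\quad\ph(\tau):=\frac1{2L\sqrt{\log L}}\sum_{n\le L,\ n\text{ odd}}\sin\frac{\pi n\tau}L\quad\text{if }\alpha=1 .
\end{equation}
In both cases $|\ph|\le\hal$ and $\|\ph\|^2+\Nn(\ph)\le C/L$. Moreover, $\bar\ph=\sum_n\frac2{\pi n}\ph_n$. This is at least $cL^{-(1+\alpha)/2}$ in the first case, and at least $c\sqrt{\log L}/L$ in the second. Hence~\eqref{key} gives~\eqref{gap}.\qed

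\section{The quantum electron gas}\label{sec:quantum}
In this section $d=2$, $s=1$ and $\mathfrak h:=L^2(\R^2;\mathbb C^2)$.

\subsection{Infinite-volume states}\label{sec:states}
We refer to~\cite[Sec.~5.2]{BR} for the CAR algebra, and to~\cite{Lew11} for localization in Fock space. Let $\mathcal S$ be the set of gauge-invariant and translation-invariant states of density one on the CAR algebra over $\mathfrak h$. The one-body density matrix of $\omega\in\mathcal S$ is a Fourier multiplier by a $2\times2$ matrix $0\le\mathsf n(k)\le1$, with $\int\operatorname{tr}\mathsf n=1$. Its kernel $\Gamma(x-y)$ thus satisfies $\|\Gamma\|_{L^2},\|\Gamma\|_{L^\infty}\le1$. The kinetic energy per unit area is
\[
\T(\omega):=\int4\pi^2|k|^2\operatorname{tr}\mathsf n(k)\,dk .
\]
Having finite density, $\omega$ is given in each bounded region by a density matrix on Fock space. So the positions of the particles form a point process $P_\omega\in\Pst$, and we write $\W(\omega):=\W(P_\omega)$.

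\begin{lemma}[Thermodynamic limit]\label{lem:thermo}
We have $\lim_NE_N(\beta)/N=e(\beta):=\inf_{\mathcal S}(\T+\beta\W)$.
\end{lemma}
The proof is in Appendix~\ref{app:thermo}. The infimum is finite, as one sees by testing it with the Fermi sea.

\paragraph{Gluing states.} Let $(\omega_j)$ be gauge-invariant states with one-body density matrices $\Gamma_j$. Let $(\chi_j)$ be a locally finite family of non-negative functions with $\sum\chi_j^2=1$. The \emph{glued state} is the pull-back of the product state $\bigotimes_j\omega_j$ by the isometry $\psi\mapsto(\chi_j\psi)_j$ from $\mathfrak h$ to $\bigoplus_j\mathfrak h$. In other words, its annihilation field is $\sum_j\chi_j(x)a_j(x)$.

We expand its two-point and four-point functions, using the gauge invariance of each $\omega_j$. The one-body density matrix is $\sum_j\chi_j\Gamma_j\chi_j$. The second factorial moment measure of the positions is that of the union of independent samples of the $P_{\omega_j}$, thinned by $\chi_j^2$, plus the exchange term
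\begin{equation}\label{exchange}
-\sum_{i\ne j}(\chi_i\chi_j)(x)\,(\chi_i\chi_j)(y)\,\operatorname{tr}\big[\Gamma_i(x,y)\Gamma_j(y,x)\big]\,dx\,dy .
\end{equation}

\subsection{Proof of Theorem~\ref{th:quantum}}
Let $\omega^\pm\in\mathcal S$ satisfy $\T^\pm+\beta\W^\pm\le e(\beta)+1$, where $\T^\pm:=\T(\omega^\pm)$ and $\W^\pm:=\W(\omega^\pm)$. These four numbers are then bounded. In Section~\ref{sec:stripes}, choose $w=\chi^2$ with $\chi\ge0$ smooth and $|\chi'|\le C$, and put $\chi_j:=\sqrt{w_j}$. Glue alternating copies of $\omega^+$ and $\omega^-$. Push the result forward by the unitary map $\psi\mapsto(J^{-1/2}\psi)\circ\Phi^{-1}$, and average over the parameters. This defines a state $\omega'\in\mathcal S$.

\paragraph{Potential energy.} The pair measure of $\omega'$ is that of the striped process built from $P_{\omega^\pm}$, up to the image of~\eqref{exchange}. This term vanishes unless $\tau(x)$ is within distance $1$ of $L\Z$. By~\eqref{transport}, and since $\Phi$ is bi-Lipschitz, it contributes at most
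\[
\frac CL\int\frac{|\Gamma^+(z)|\,|\Gamma^-(z)|}{|z|}\,dz\le\frac CL
\]
to $\int gG_R\,dh$. By~\eqref{fatou}, $\W(\omega')$ satisfies the upper bound in~\eqref{en}.

\paragraph{Kinetic energy.} A function $\psi$ in the $j$-th copy is sent to $(J^{-1/2}\chi_j\psi)\circ\Phi^{-1}$, whose Dirichlet energy is
\[
\int\chi_j^2\,|\partial_{\theta^\perp}\psi|^2+J^{-1}\big|\partial_\theta(J^{-1/2}\chi_j\psi)\big|^2 .
\]
Expand the square and take the trace against $\Gamma_j$. The cross term vanishes because $\omega_j$ has constant density. Let $\T_{j,\theta}$ be the part of $\T(\omega_j)$ in the direction $\theta$. The kinetic energy density in the variable $x$ is then
\[
\sum_j\chi_j^2\big(\T(\omega_j)+(J^{-2}-1)\T_{j,\theta}\big)+J^{-1}\sum_j\big|\partial_\theta(J^{-1/2}\chi_j)\big|^2 .
\]
We have $J^{-2}-1=2\ph+O(\ph^2)$, $\E_\theta\T_{j,\theta}=\hal\T(\omega_j)$ and $\E\xi^{-2}<\infty$. By~\eqref{transport},
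\begin{equation}\label{kin}
\T(\omega')\le\frac{\T^++\T^-}2+\frac{\bar\ph}2(\T^+-\T^-)+C\Big(\frac1L+\|\ph\|^2+\|\ph'\|^2\Big).
\end{equation}

\paragraph{Conclusion.} We follow Section~\ref{sec:proofmain}, with~\eqref{kin} in place of Lemma~\ref{lem:ent}. Step 1 is unchanged. In Step 2, assume that $\T^\pm+\beta\W^\pm\le e(\beta)+1/L$. Then $\T^+-\T^-=-\beta(\W^+-\W^-)+O(1/L)$. The terms linear in $\bar\ph$ in the bound on $\T(\omega')+\beta\W(\omega')$ add up to
\[
\frac{\bar\ph}2(\T^+-\T^-)+\frac{\beta\bar\ph}4(\W^+-\W^-)=-\frac{\beta\bar\ph}4(\W^+-\W^-)+O(1/L).
\]
This time we label the states so that $\W^+\ge\W^-$. The second function in~\eqref{choice} satisfies $\|\ph'\|\le\pi\|\ph\|$. We therefore obtain~\eqref{key} for this function, and hence $|\W^+-\W^-|\le C(\log L)^{-1/2}$. The deduction of Theorem~\ref{th:heat} from Proposition~\ref{prop:main} now applies to the concave function $e$.\qed

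\appendix
\section{Auxiliary proofs}\label{app}
\subsection{Identification with the electric energy}\label{app:elec}
We recall the definition from~\cite{LS}; see also~\cite[Sec.~2--3]{Leb16}. Let $\mathsf k=0$ if $s=d-2$, and $\mathsf k=1$ otherwise. Write the points of $\R^{d+\mathsf k}$ as $(x,y)$, and let $b:=s-d+2-\mathsf k$, so that $-\operatorname{div}(|y|^b\nabla g)=\mathsf c\,\delta_0$ for a constant $\mathsf c>0$. Let $g_\eta:=\min(g,g(\eta))$. Then $-\operatorname{div}(|y|^b\nabla g_\eta)=\mathsf c\,\delta^\eta$, where $\delta^\eta$ is a probability measure on the sphere of radius $\eta$. A field $E$ is \emph{compatible} with $X$ if $-\operatorname{div}(|y|^bE)=\mathsf c\,\nu$, and its truncation is $E_\eta:=E-\nabla(g-g_\eta)*X$. In our normalization, the electric energy of $P\in\Pst$ is the infimum, over compatible random fields that are stationary jointly with $X$, of
\[
\lim_{\eta\to0}\frac1{2\mathsf c}\big(\|E_\eta\|^2-\mathsf c\,g(\eta)\big),\qquad\|E\|^2:=\E\int_{\square_1\times\R^{\mathsf k}}|y|^b|E|^2 .
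\]
If it is finite, the discrepancy estimates of~\cite{LS} give $\E(X(\square_R)-R^d)^2=o(R^{2d})$. So, whichever of the two energies is finite, $P$ has second moments and $S_P(\{0\})=0$. We assume this from now on.

Let $g^\eta$ be the restriction of $g_\eta*\delta^\eta$ to $\R^d$. It is continuous, $\hat g^\eta\ge0$ away from $0$, and $g^\eta(0)=g(\eta)$. It equals $g$ outside $B_{2\eta}$, and lies between $g(3\eta)$ and $g$ inside. Applying~\eqref{parseval} to mollifications of $g^\eta-g_1$, we get
\begin{equation}\label{eta}
\int\hat g^\eta\,dS_P-g(\eta)=\int(g^\eta-g_1)\,dh_P+\Ll(P)-g_1(0)\xrightarrow[\eta\to0]{}2\W(P).
\end{equation}

Let $\phi_j\in C_c^\infty(\R^d\setminus\{0\})$ be even, non-negative, and increase to $1$. Let $\nu_j$ be the image of $\nu$ by the Fourier multiplier $\phi_j$, and let $V_j:=g_\eta*\nu_j$. This is a centered stationary potential, which decays exponentially in $y$. Integrating by parts, we find, for any stationary compatible $E$ with $\|E_\eta\|<\infty$,
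\[
\|\nabla V_j\|^2=\mathsf c\int\hat g^\eta\phi_j^2\,dS_P,\qquad\langle E_\eta,\nabla V_j\rangle=\mathsf c\int\hat g^\eta\phi_j\,dS_P .
\]
The Cauchy--Schwarz inequality gives $\|E_\eta\|^2\ge\mathsf c\int\hat g^\eta\,dS_P$. By~\eqref{eta}, the electric energy is at least $\W(P)$.

Conversely, if $\W(P)<\infty$, the same computation shows that $\nabla V_j$ converges for $\|\cdot\|$ to a centered gradient field $E'$. The field $E:=E'+\nabla(g-g_\eta)*\nu$ is stationary and compatible. It does not depend on $\eta$, because $\nabla(g_\eta-g_{\eta'})*\nu_j\to\nabla(g_\eta-g_{\eta'})*\nu$. Its truncation is $E_\eta=E'-\nabla(g-g_\eta)*\Leb$. The last term is deterministic; it vanishes if $\mathsf k=0$, and has squared norm $O(\eta^\alpha)$ if $\mathsf k=1$. Thus $\|E_\eta\|^2=\mathsf c\int\hat g^\eta\,dS_P+o(1)$, and the two energies are equal.\qed

\subsection{Proof of Lemma~\ref{lem:thermo}: the quantum thermodynamic limit}\label{app:thermo}
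Fix $\eps\in(0,1)$. If $Y$ has $N$ points in a disc $\La$, and $\uu$ is the uniform probability measure on $\La$, the energy of $Y$ in the background $N\uu$ is
\begin{equation}\label{finite}
\hal\sum_{y\ne y'\in Y}g_0(y-y')-N\!\int g_0*\uu\,dY+\frac{N^2}2\int g_0*\uu\,d\uu+\hal D(Y-N\uu)-\frac N2g_1(0).
\end{equation}

\paragraph{Upper bound.} Let $\omega\in\mathcal S$ have finite energy, and let $\La=B_L$ have area $(1+\eps)N$. Localize $\omega$ with a function $\chi\in C_c^\infty(\La,[0,1])$ equal to $1$ on $B_{L-1}$, with $|\nabla\chi|\le C$. The result is a mixture of states with definite particle numbers, and its kinetic energy is at most $|\La|\T(\omega)+O(L)$. Its positions $X'$ are those of $\omega$ thinned by $\chi^2$. By Lemma~\ref{lem:ball}, their number $n'$ satisfies $n'/|\La|\to1$ in $L^2$.

The points of $X_\La-X'$ lie in $O(L)$ unit cells along the boundary, and $0\le g_1(x)\le C/(1+|x|)$. So the neutral measure $X_\La-X'-(X(\La)-n')\uu$ has expected $D$-energy $O(L\log L)$. Lemma~\ref{lem:ball} then gives $\E D(X'-n'\uu)=|\La|\Ll(P_\omega)+o(N)$.

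Condition on the event $\{n'\ge N\}$, whose probability tends to one, and take the partial trace over $n'-N$ particles. This gives a mixed state of $N$ fermions, whose positions $Y$ are obtained by deleting uniformly chosen points. The conditioning multiplies the expectation of a non-negative quantity by at most $1+o(1)$. The deletion decreases the kinetic energy and the first term of~\eqref{finite}. As in~\eqref{var}, the conditional mean of $D(Y-N\uu)$ is at most $D(X'-n'\uu)+C(n'-N)$. Since $Y\le X_\La$, the two background terms of~\eqref{finite} have total expectation at most $-\frac N2\int g_0+C\eps N+o(N)$. Shrinking $\La$ to area $N$, we obtain
\[
\limsup_NE_N(\beta)/N\le\T(\omega)+\beta\W(\omega)+C_\omega\eps .
\]

\paragraph{Lower bound.} Now let $\La=B_L$ have area $N$. Let $\Psi$ be a ground state of~\eqref{HN}, with kinetic energy $N\T_\Psi$ and random positions $X$. Define
\[
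\rho_\Psi:=\frac1N\E\sum_{x\ne y\in X}\delta_{y-x},\qquad h_\Psi:=\rho_\Psi-\Leb,\qquad S_\Psi(dk):=\frac1N\E\big|\widehat{X-\mathbf 1_\La}(k)\big|^2dk .
\]
Since $g_0*\mathbf 1_\La\le\int g_0$, formula~\eqref{finite} gives
\begin{equation}\label{lower}
\frac{E_N(\beta)}N\ge\T_\Psi+\frac\beta2\Big(\int g_0\,dh_\Psi+\int\hat g_1\,dS_\Psi-g_1(0)\Big)-o(1).
\end{equation}
By the upper bound, each term on the right is bounded. As in~\eqref{apriori}, it follows that $\int\m\,dS_\Psi\le C$.

Choose $0\le\chi\in C_c^\infty(B_2)$ such that $\sum_{j\in\Z^2}\chi^2(\cdot-j)=1$ and $\int\chi^4\ge1-\eps$. Let $\gamma(z):=\int\chi^2(x)\chi^2(x+z)\,dx\in[0,1]$. Fix a large integer $M$, and let $\ell\in\{2^{M+1},\dots,2^{2M}\}$.

Average the translates of $\Psi$ by the vectors of $B_{L+2\ell}$. On $B_{2\ell}$, the resulting state has constant density $\rho:=N/|B_{L+2\ell}|$, which tends to $1$ as $N\to\infty$. There, its kinetic energy density is $\rho\T_\Psi$, its pair measure is $\rho\,\rho_\Psi$, and its one-body kernel is that of a Fourier multiplier between $0$ and $1$. Glue the translates of this state by $\ell j$, $j\in\Z^2$, using the functions $\chi(\cdot/\ell-j)$ as in Section~\ref{sec:states}, and average over translations. We get a translation-invariant state of density $\rho$, with kinetic energy at most $\T_\Psi+C_\eps\ell^{-2}$. Its pair measure is
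\[
\rho^2\Leb+\rho\,\gamma(\cdot/\ell)\,(\rho_\Psi-\rho\Leb),
\]
up to the exchange term. The latter has energy $O(\eps)$, because $\sum_{i\ne j}\chi_i^2\chi_j^2$ has mean at most $\eps$. Dilating to density one and using~\eqref{fatou}, we obtain
\begin{equation}\label{glued}
e(\beta)\le\T_\Psi+\frac\beta2\int g\,\gamma(\cdot/\ell)\,dh_\Psi+C\eps+C_\eps\ell^{-2}+o(1).
\end{equation}

For $M$ large, $\int g_0\gamma(\cdot/\ell)\,dh_\Psi\le\int g_0\,dh_\Psi+C\eps$. The kernel $K_\ell:=g_1\gamma(\cdot/\ell)$ is non-negative with compact support. Expanding its quadratic form on $X-\mathbf 1_\La$ gives
\[
\int K_\ell\,dh_\Psi\le\int\hat K_\ell\,dS_\Psi-(1-\eps)g_1(0)+o(1).
\]
Now $\hat K_\ell=\hat g_1*(\ell^2\hat\gamma(\ell\,\cdot))$, where $\hat\gamma$ is a non-negative Schwartz function of mass at most one. With $r:=\min(|k|,1)$, we claim that
\[
\hat K_\ell(k)\le\hat g_1(k)+C_\eps\,\m(k)\min\big(\ell r,(\ell r)^{-1}\big).
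\]
If $\ell r\le1$, this follows from $\|K_\ell\|_{L^1}\le C\ell$. If $\ell r>1$, split the convolution according to the argument $p$ of $\hat\gamma(\ell\,\cdot)$. For $|p|\le|k|/2$, use $|\hat g_1(k-p)-\hat g_1(k)|\le C|p|\m(k)/r$. For $|p|>|k|/2$, use $\hat\gamma(\ell p)\le C_\eps(\ell r)^{-1}(1+\ell|p|)^{-3}$ and~\eqref{dom}.

The sum of $\min(\ell r,(\ell r)^{-1})$ over dyadic $\ell$ is at most $4$. Hence one of our $M$ values of $\ell$ satisfies $\int\hat K_\ell\,dS_\Psi\le\int\hat g_1\,dS_\Psi+C_\eps/M$. Comparing~\eqref{glued} with~\eqref{lower}, we conclude that
\[
e(\beta)\le\liminf_NE_N(\beta)/N+C\eps+C_\eps/M .
\]
Let $M\to\infty$, and then $\eps\to0$.\qed

\end{document}
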